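\documentclass[reqno,letterpaper,11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[margin=1.1in]{geometry}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\A{\mathscr A}
\def\PP{\mathscr P}
\def\e{\epsilon}
\def\del{\partial}
\def\tensor{\otimes}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\chid}{\chi_{\mathrm{det}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Free Entropy as a Determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}
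\maketitle

\begin{abstract}
We give a closed, microstates-free formula for the microstates free entropy $\chi$ of several non-commuting variables. To a free Gibbs law with an arbitrary polynomial potential we attach a positive operator $K$, whose trace is the free Fisher information. The trace of $K^{-1}$ is at most the variance. We prove that, when the two are equal, $\chi$ is $-\frac12\log\det K$ plus an explicit polynomial in the moments; in general, the error is bounded by a multiple of their difference. No convexity or small coupling is assumed. The formula is exact for all strictly rank-one convex potentials, and also for laws whose non-microstates entropy $\chi^\ast$ exceeds $\chi$ by an arbitrarily large amount. It therefore unifies free entropy with free Fisher information in a regime where the Unification Conjecture is false.
\end{abstract}

\tableofcontents

\section{Introduction}\label{section introduction}

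Let $A=(A_1,\ldots,A_n)$ be Hermitian matrices of size $N+1$. When $n=1$, unitarily invariant integrals over $A$ are computed by diagonalizing. When $n\ge2$ there is no common eigenbasis, but we can still cut all the matrices by one projection of corank one:
\begin{equation}\label{eq border}
A_i=\begin{bmatrix} a_i & v_i^\ast\\ v_i & A_i'\end{bmatrix},\qquad a_i\in\R,\quad v_i\in\C^N .
\end{equation}
The Euclidean volume for the inner product $\sum_i\Tr(A_iB_i)$ then factors as
\begin{equation}\label{eq volume}
dA=2^{nN}\,dA'\,da\,dv,
\end{equation}
where $dv$ is Lebesgue measure on $\C^{nN}$. The trace of a polynomial in $A$ depends on $v$ only through finitely many quadratic forms. One may therefore hope that the integral over $v$ is essentially Gaussian, and hence is a determinant.

Our aim is to turn this into a formula for free entropy. Let $x=(x_1,\ldots,x_n)$ be self-adjoint generators of a tracial $W^\ast$-probability space $(\A,\tau)$. Voiculescu's microstates free entropy $\chi(x)$ measures the volume of the matrix approximations of $x$, cf.\ Section \ref{sect entropy}. For one variable with spectral measure $\mu$,
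\begin{equation}\label{eq log energy}
\chi(x)=\iint\log|r-s|\,\mu(dr)\,\mu(ds)+\frac34+\frac12\log 2\pi .
\end{equation}
For several variables, the {\em Unification Conjecture} proposed to compute $\chi$ by integrating free Fisher information along a free Brownian motion. The additive Brownian motion gives the entropy $\chi^\ast$ of \cite{V5}, and the liberation process gives the mutual information $i^\ast$ of \cite{V6}. Collins and Kemp \cite{CK} proved the liberation form of the conjecture for two projections of trace $\frac12$; see \cite{IU} for another proof, and \cite{Hamdi} for general traces. The inequality $\chi\le\chi^\ast$ always holds \cite{BCG}, and equality is known for the Gibbs laws of suitable convex potentials \cite{Dab16,Jekel20}. In general, however, the conjecture is false: OpenAI \cite{OpenAI} has constructed a tuple with $-\infty<\chi<\chi^\ast$; see also \cite{Jekel26}. The question behind the conjecture remains. Can $\chi$ be computed from the conjugate variables, without counting matrices?

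We answer this for a large class of {\em Gibbs tuples}. These are the tuples whose law $\mu$ maximizes $\chi(\nu)-\nu(V)$, locally or up to a quadratic error, for some self-adjoint polynomial $V$; cf.\ Definition \ref{def Gibbs}. Their conjugate variables are given by the cyclic derivatives $\xi_i=\mathscr D_iV$. Let $\del_j$ denote the free difference quotients, and define a self-adjoint $n\times n$ matrix of polynomials by
\begin{equation}\label{eq K}
K_{ij}=(\id\tensor\mu)(\del_j\xi_i).
\end{equation}
We call $K(x)\in M_n(\A)$ the {\bf Fisher operator}. Write $\Tr_\tau=\Tr\tensor\tau$ for the trace on $M_n(\A)$ of total mass $n$, and $\Var(x)=\sum_i(\tau(x_i^2)-\tau(x_i)^2)$.

\begin{proposition}\label{prop CR}
The Fisher operator of a Gibbs tuple is positive and injective, and $\Tr_\tau K(x)$ is the free Fisher information $\Phi^\ast(x)$. Moreover
\begin{equation}\label{eq m}
m(x)\equiv\Var(x)-\Tr_\tau\big(K(x)^{-1}\big)\ge0 .
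\end{equation}
\end{proposition}

\noindent By Jensen's inequality, this refines the free Cram\'er--Rao inequality $\Var(x)\Phi^\ast(x)\ge n^2$. The number $m(x)$ is the part of the variance that is not accounted for by a Gaussian column with covariance $K^{-1}$. By analogy with the ideal Bose gas we call it the {\bf condensate}, and we say that $x$ is {\bf uncondensed} if $m(x)=0$.

One more ingredient is needed. Write a word $w$ of length $k\ge1$ around a circle. A non-empty subset $J$ of the $k$ gaps between its letters cuts it into words $w^J_1,\ldots,w^J_{|J|}$. Set
\begin{equation}\label{eq c}
c_\mu(w)=\sum_{J\neq\emptyset}(-1)^{|J|-1}\mu(w_1^J)\cdots\mu(w^J_{|J|}),\qquad c_\mu(1)=1,
\end{equation}
and extend linearly. For instance, $c_\mu(t_1t_2)=2\mu(t_1t_2)-\mu(t_1)\mu(t_2)$. Now define
\begin{equation}\label{eq chidet}
\boxed{\;\chid(x)=\frac n2\log(2\pi e)+\frac n4-\frac12\Tr_\tau\log K(x)-\frac12\big(c_\mu(V)-\mu(V)\big).\;}
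\end{equation}
Here $\Tr_\tau\log K(x)$ is the logarithm of a Fuglede--Kadison determinant; it is finite by Proposition \ref{prop CR}. Equation \ref{eq chidet} involves no microstates, and no integration along a flow. The following is our main theorem.

\begin{theorem}\label{thm main}
Let $V$ be any self-adjoint polynomial, and let $x$ be a Gibbs tuple with potential $V$ and cutoff $R$. There is a constant $C=C(n,V,R)$ such that
\[ 0\le\chid(x)-\chi(x)\le C\,m(x). \]
In particular, if $x$ is uncondensed then $\chi(x)=\chid(x)$.
\end{theorem}

The condition $m(x)=0$ is a single scalar identity for the law of $x$. It can often be checked without knowing that law. Call $V$ {\bf strictly rank-one convex} if $\frac{d^2}{ds^2}\Tr V(A+sH)|_{s=0}>0$ for every tuple $A$ of Hermitian matrices and every non-zero tuple of the form $H_i=v_ie^\ast+ev_i^\ast$, where $e,v_1,\ldots,v_n$ are vectors. Every uniformly convex potential has this property.

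\begin{theorem}\label{thm criterion}
Let $x$ be a Gibbs tuple with potential $V$. Suppose that $K(Y)$ is positive definite for every tuple $Y$ of Hermitian matrices with $\|Y_i\|\le\|x_i\|$. Then $x$ is uncondensed, and so $\chi(x)=\chid(x)$. The hypothesis holds whenever $V$ is strictly rank-one convex.
\end{theorem}

We record two consequences. The first evaluates the free energy of a multi-matrix model from its limit law. The usual method, integration in a coupling constant, needs the limit law along a whole path of potentials; here one potential suffices.

\begin{corollary}\label{cor free energy}
Let $V$ be a self-adjoint polynomial. Suppose that, under the probability measures $Z_N^{-1}e^{-N\Tr V(A)}\,dA$ on $\{\|A_i\|\le R\}$, the empirical law of $A$ converges in probability to the law $\mu$ of a tuple $x$ with $\max_i\|x_i\|<R$. Then $x$ is a Gibbs tuple. If it is uncondensed, then
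\[ \lim_{N\to\infty}\Big(\frac1{N^2}\log Z_N+\frac n2\log N\Big)=\chid(x)-\mu(V), \]
and the $\limsup$ in the definition of $\chi(x)$ may be replaced by a $\liminf$.
\end{corollary}

The second concerns the microstates mutual information, which $i^\ast$ was designed to compute. By \cite{HMU}, the orbital free entropy satisfies $\chi(x)=\chi_{\mathrm{orb}}(x_1,\ldots,x_n)+\sum_i\chi(x_i)$. Theorem \ref{thm main} therefore gives the following.

\begin{corollary}\label{cor orbital}
For an uncondensed Gibbs tuple, $-\chi_{\mathrm{orb}}(x_1,\ldots,x_n)=\sum_i\chi(x_i)-\chid(x)$. Every term on the right is given by Equation \ref{eq log energy} or Equation \ref{eq chidet}.
\end{corollary}

One might suspect that $\chid$ merely evaluates the integral defining $\chi^\ast$, and so is correct only where the Unification Conjecture holds. Our last theorem shows that this is not the case.

\begin{theorem}\label{thm gap}
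For every $L>0$ there is an uncondensed Gibbs tuple $x$, consisting of explicit polynomials in free semicircular variables, such that
\[ -\infty<\chi(x)=\chid(x)\le\chi^\ast(x)-L . \]
\end{theorem}

\noindent The fact that $\chi$ can be finite and smaller than $\chi^\ast$ is due to \cite{OpenAI}, and we claim no novelty for it. The new assertion is that $\chid$ remains exact when this happens. We give a self-contained construction, since we need an example whose condensate can be computed.

\begin{remark}
Passing from $N$ to $N+1$ is an old idea. It is the cavity method of spin glass theory, cf.\ \cite{ASS}, and for matrix models it is the renormalization group of Br\'ezin and Zinn-Justin \cite{BZJ}. The principle that the action of one added row is twice the planar free energy appears in the physics literature in \cite{Ferrari}. The operators $(\id\tensor\tau)\del_j$ go back to the dual systems of \cite{V5}, and Equation \ref{eq Gram} below is a matrix form of an identity of Dabrowski \cite{Dab10}. Halpern and Schwartz \cite{HS} studied the algebra of such operators formally; the vanishing of $m(x)$ corresponds to their completeness relation. A general theory relating volumes of sets of vectors to Fuglede--Kadison determinants is given by Austin \cite{Austin}. Earlier rigorous evaluations of multi-matrix free energies use small coupling \cite{GMS}, convexity \cite{Dab16,Jekel20}, or a reduction to spherical integrals \cite{Guionnet}.
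\end{remark}

\begin{remark}\label{remark limits}
We do not obtain a formula for $\chi$ on all laws. When $m(x)>0$ the inequality $\chi\le\chid$ can be strict, even for $n=1$ (Example \ref{example well}), and we do not evaluate the difference. Nor do we settle whether the $\limsup$ defining $\chi$ can always be replaced by a $\liminf$.
\end{remark}

The rest of Section \ref{section introduction} collects background. Section \ref{section Fisher} relates the Fisher operator to a corner of the standard representation, and proves Proposition \ref{prop CR} and the criterion in Theorem \ref{thm criterion}. Section \ref{section flow} proves Theorem \ref{thm main} and Corollary \ref{cor free energy}. Section \ref{section unification} proves Theorem \ref{thm gap}.

\subsection{Free Entropy and Gibbs Tuples}\label{sect entropy}

Let $\PP=\C\langle t_1,\ldots,t_n\rangle$, with $t_i^\ast=t_i$. On a word $w$, set $\del_iw=\sum_{w=pt_iq}p\tensor q$ and $\mathscr D_iw=\sum_{w=pt_iq}qp$. The {\bf law} of $x$ is the functional $\mu(p)=\tau(p(x))$. Let $\Sigma_R$ be the compact set of laws of tuples with $\|x_i\|\le R$. A tuple $A$ of Hermitian matrices has the empirical law $\nu_A(p)=\tr p(A)$, where $\tr$ is the normalized trace. With $R$ fixed, the topology of $\Sigma_{R+1}$ is given by the Hilbert norm
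\[ \|\nu\|^2=\sum_w\big(2n(R+1)\big)^{-2|w|}\,|\nu(w)|^2 . \]
For $\nu\in\Sigma_R$, put
\[ \chi_R(\nu)=\inf_{O\ni\nu}\ \limsup_{N\to\infty}\Big(\frac1{N^2}\log\mathrm{Vol}\{A\in(M_N^{sa})^n\colon\|A_i\|\le R,\ \nu_A\in O\}+\frac n2\log N\Big), \]
where $O$ runs over open neighborhoods. This function is upper semicontinuous and bounded above. The {\bf free entropy} is $\chi(x)=\sup_R\chi_R(\mu)$, and it equals $\chi_R(\mu)$ as soon as $R>\max_i\|x_i\|$, cf.\ \cite{V2}.

\begin{definition}\label{def Gibbs}
Let $V=V^\ast\in\PP$. A tuple $x$ with law $\mu$ is a {\bf Gibbs tuple} with potential $V$ and cutoff $R>\max_i\|x_i\|$ if $\chi(x)>-\infty$ and, for some $\Lambda\ge0$,
\begin{equation}\label{eq Gibbs}
\chi_R(\nu)-\nu(V)\le\chi(x)-\mu(V)+\Lambda\|\nu-\mu\|^2\qquad\text{for all }\nu\in\Sigma_R .
\end{equation}
\end{definition}

\noindent The usual free Gibbs laws correspond to $\Lambda=0$. Taking $\Lambda$ large also admits local maximizers, and maximizers for smooth multi-trace potentials (with $V$ the linearized potential).

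For self-adjoint polynomials $p_i$, Voiculescu's change of variables formula gives $\chi(x+\e p(x))=\chi(x)+\e\sum_i\mu\tensor\mu(\del_ip_i)+o(\e)$. Hence, as in \cite[Section 3.7]{Vsurvey}, a Gibbs tuple satisfies the Schwinger--Dyson equation
\begin{equation}\label{eq SD}
\mu(p\,\xi_i)=\mu\tensor\mu(\del_ip),\qquad p\in\PP,\quad \xi_i=\mathscr D_iV .
\end{equation}
Note that $\del_j\xi_i$ is the sum of $p\tensor q$ over all ways of reading a monomial of $V$ cyclically as $t_i\,p\,t_j\,q$. Therefore $\del_i\xi_j$ is the flip of $\del_j\xi_i$ and, since $V=V^\ast$, we have $K_{ij}^\ast=K_{ji}$ in $\PP$.

\subsection{Free Fisher Information}\label{sect Fisher}

The material here is from \cite{V5}. The {\bf conjugate variables} of a tuple $x$ are the vectors $\xi_i(x)\in L^2(W^\ast(x))$, if they exist, that satisfy Equation \ref{eq SD}. Put $\Phi_i(x)=\|\xi_i(x)\|_2^2$ and $\Phi^\ast=\sum_i\Phi_i$. If $z$ is a free family of standard semicircular variables, free from $x$, then
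\begin{equation}\label{eq chistar}
\chi^\ast(x)=\frac n2\log(2\pi e)+\frac12\sum_{i=1}^n\int_0^\infty\Big(\frac1{1+t}-\Phi_i(x+\sqrt t\,z)\Big)\,dt .
\end{equation}
Let $\tilde x_i=x_i+\sqrt{r_i}\,z_i$ with $r_i\ge0$. Then $\xi_i(\tilde x)$ is the conditional expectation of $\xi_i(x)$ onto $W^\ast(\tilde x)$. If $r_i>0$, it is also the conditional expectation of $z_i/\sqrt{r_i}$. These two vectors are orthogonal, and their best convex combination gives the Stam inequality in each coordinate:
\begin{equation}\label{eq Stam}
\Phi_i(\tilde x)\le\big(\Phi_i(x)^{-1}+r_i\big)^{-1}.
\end{equation}

\section{The Fisher Operator}\label{section Fisher}

In this section we use only Equation \ref{eq SD}. Inner products are linear in the first variable.

\subsection{A Corner of the Standard Representation}

Let $x_i$ act on $L^2(\A)$ by left multiplication, and let $P$ be the projection onto the vector $1$. Decomposing $x_i$ with respect to $P$ as in Equation \ref{eq border} gives
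\[ a_i=\tau(x_i),\qquad v_i=x_i-\tau(x_i)\in L^2_0\equiv L^2(\A)\ominus\C1,\qquad x_i'=P^\perp x_i|_{L^2_0}. \]
Let $L_j=(\id\tensor\mu)\del_j\colon\PP\to\PP$, so that $K_{ij}=L_j\xi_i$ and
\begin{equation}\label{eq L}
L_j(t_kp)=t_kL_jp+\delta_{jk}\,\mu(p).
\end{equation}
Equation \ref{eq SD} with $p=1$ shows that $\xi_i(x)\in L^2_0$.

\begin{lemma}\label{lemma identities}
For $p,q\in\PP$,
\begin{align}
P^\perp p(x)&=\sum_j(L_jp)(x')\,v_j,\label{eq expand}\\
\langle p(x')\xi_i(x),\,q(x)\rangle&=\mu\big((L_iq)^\ast p\big).\label{eq adjoint}
\end{align}
\end{lemma}

\begin{proof}
We have $P^\perp x_kp(x)=x_k'P^\perp p(x)+\mu(p)v_k$. Together with Equation \ref{eq L}, this proves Equation \ref{eq expand} by induction on the degree.

Put $T_ip=p\xi_i-L_ip$. Applying Equation \ref{eq SD} to $q^\ast p$ and using the product rule,
\[ \mu(q^\ast p\,\xi_i)=\mu\big((L_iq)^\ast p\big)+\mu(q^\ast L_ip). \]
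Thus $\mu(q^\ast T_ip)=\mu((L_iq)^\ast p)$, and in particular $(T_ip)(x)\in L_0^2$. Since $T_i(t_kp)$ and $t_kT_ip$ differ by a scalar, it follows that $(T_i(t_kp))(x)=x_k'\,(T_ip)(x)$. By induction $(T_ip)(x)=p(x')\xi_i(x)$, which proves Equation \ref{eq adjoint}.
\end{proof}

Let $\mathcal N\subseteq L^2_0$ be the closed span of the vectors $p(x')\xi_i(x)$. This subspace reduces each $x_i'$. Write $v_j=v_j^{\mathrm a}+v_j^{\mathrm s}$ with $v_j^{\mathrm a}\in\mathcal N$ and $v_j^{\mathrm s}\perp\mathcal N$. We regard $v$, $v^{\mathrm a}$, $v^{\mathrm s}$ as column vectors in $(L^2_0)^n$, on which the matrix $K(x')$ acts. The following statement contains Proposition \ref{prop CR}.

\begin{proposition}\label{prop structure}
The operator $K(x)$ is positive and injective, $\Tr_\tau K(x)=\Phi^\ast(x)$, and $K(x)^{-1}$ is integrable. Moreover:
\begin{itemize}
\item[(1)] $\langle p(x')v_j^{\mathrm a},v_i^{\mathrm a}\rangle=\tau\big(p(x)[K(x)^{-1}]_{ji}\big)$ for all $p\in\PP$. In particular $m(x)=\|v^{\mathrm s}\|^2$.
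\item[(2)] $K(x')v^{\mathrm s}=0$.
\item[(3)] $\langle\,|K(x')|\,v,v\rangle=n$.
\end{itemize}
\end{proposition}

\begin{proof}
In this proof $K$ stands for $K(x)$. By Equation \ref{eq adjoint},
\[ \langle p(x')\xi_i(x),q(x')\xi_j(x)\rangle=\langle(q^\ast p)(x')\xi_i(x),\xi_j(x)\rangle=\mu(K_{ji}^\ast\,q^\ast p)=\mu(pK_{ij}q^\ast). \]
So, for a row of polynomials $\mathbf p=(p_1,\ldots,p_n)$,
\begin{equation}\label{eq Gram}
\Big\|\sum_ip_i(x')\xi_i(x)\Big\|^2=\tau\big(\mathbf p(x)\,K\,\mathbf p(x)^\ast\big).
\end{equation}
Polynomial rows are dense in the space $L^2(\A)^{1\times n}$ of all rows. Hence $K\ge0$, and $\tau(K_{ii})=\Phi_i(x)$. Equation \ref{eq adjoint} with $q=t_j$ gives
\begin{equation}\label{eq pairing}
\Big\langle\sum_ip_i(x')\xi_i(x),\,v_j\Big\rangle=\mu(p_j).
\end{equation}
Therefore $|\tau(r_j)|\le\|v_j\|\,\|\mathbf rK^{1/2}\|_2$ for every row $\mathbf r\in L^2(\A)^{1\times n}$. Taking for $\mathbf r$ the $j$th row of the projection onto $\ker K$, we see that this projection has trace $0$. So $K$ is injective.

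It follows that $U(\mathbf p(x)K^{1/2})=\sum_ip_i(x')\xi_i(x)$ defines a unitary $U$ from $L^2(\A)^{1\times n}$ onto $\mathcal N$. It carries left multiplication by $x_k$ to $x_k'$. Let $\zeta$ be the matrix whose $j$th row is $U^{-1}v_j^{\mathrm a}$. Equation \ref{eq pairing} says that $\zeta K^{1/2}=1$. Thus $K^{-1/2}=\zeta$ is square integrable, and (1) follows.

Next, $\sum_jK_{ij}(x')v_j^{\mathrm a}$ is the image under $U$ of the $i$th row of $K\zeta=K^{1/2}$, and so it equals $\xi_i(x)$. By Equation \ref{eq expand} with $p=\xi_i$, we also have $\sum_jK_{ij}(x')v_j=\xi_i(x)$. Subtracting proves (2). Finally, the restriction of $K(x')$ to $\mathcal N^n$ is unitarily equivalent to left multiplication by $K$, and so is positive. With (2), this gives $|K(x')|v=K(x')v^{\mathrm a}=(\xi_i(x))_i$. Since $\langle\xi_i(x),v_i\rangle=1$, this proves (3).
\end{proof}

\subsection{The Proof of Theorem \ref{thm criterion}}

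We show that $m(x)=0$; the formula for $\chi$ is then a case of Theorem \ref{thm main}. Let $Y$ be the compression of $x'$ to the finite-dimensional span of the vectors $w(x')v_j^{\mathrm s}$, with $|w|\le\deg V$ and $1\le j\le n$. Then $\|Y_i\|\le\|x_i\|$, and $K(Y)v^{\mathrm s}=K(x')v^{\mathrm s}=0$ by Proposition \ref{prop structure}. The hypothesis forces $v^{\mathrm s}=0$.

Now suppose that $V$ is strictly rank-one convex. Let $X$ be the compression of $x$ to the span of the vectors $w(x)$ with $|w|\le\deg V$, and let $e$ be the vector $1$. Then $\langle q(X)e,e\rangle=\mu(q)$ when $\deg q\le\deg V$. Given Hermitian matrices $Y$ and vectors $u_1,\ldots,u_n$ in their space, put $A=Y\oplus X$ and $H_i=u_ie^\ast+eu_i^\ast$. Writing $\del_j\xi_i=\sum p\tensor q$, we have
\begin{align*}
\frac{d^2}{ds^2}\Tr V(A+sH)\Big|_{s=0}&=\sum_{i,j}\sum\Tr\big(H_i\,p(A)\,H_j\,q(A)\big)\\
&=\sum_{i,j}\sum\Big(\langle p(Y)u_j,u_i\rangle\mu(q)+\mu(p)\langle q(Y)u_i,u_j\rangle\Big).
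\end{align*}
Since $\del_i\xi_j$ is the flip of $\del_j\xi_i$, this equals $2\langle K(Y)u,u\rangle$. Hence $K(Y)>0$. \hfill$\square$

\begin{example}\label{example quartic}
Let $V=\frac14\sum_it_i^4+\frac12\sum_{i,j}J_{ij}t_it_j$, where $J$ is real and symmetric, $J_{ii}\le0$, and the eigenvalues of $J$ exceed $-1/\sqrt2$. Unless $J=0$, this potential is not convex, even in rank-one directions. Let $x$ be a Gibbs tuple for $V$, and let $x_i$ have mean $a_i$ and variance $\sigma_i$. Then
\[ K(Y)=\mathrm{diag}\big(Y_i^2+a_iY_i+\sigma_i+a_i^2\big)+J\ \ge\ \mathrm{diag}\big(\sigma_i+\tfrac34a_i^2\big)+J . \]
By the Cauchy--Schwarz inequality, $1\le\sigma_i\,\mu(K_{ii})\le\sigma_i(2\sigma_i+3a_i^2)\le2(\sigma_i+\frac34a_i^2)^2$. So $K(Y)>0$, and $\chi(x)=\chid(x)$.
\end{example}

\begin{example}\label{example well}
Let $n=1$ and $V=\frac14t^4-\frac b2t^2$, where $b=\omega+\omega^{-1}$ and $\omega\ge1$. The Gibbs variable $x$ is symmetric, and $x^2-b$ is a standard semicircular variable. Equation \ref{eq log energy} gives $\chi(x)=\frac12\log(2\pi e)+\frac18$. On the other hand,
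\[ K(x)=x^2,\qquad m(x)=\omega,\qquad \tau(\log x^2)=\log\omega+\frac1{2\omega^2},\qquad c_\mu(V)-\mu(V)=\frac{3-b^2}4 . \]
Hence $\chid(x)-\chi(x)=\frac18(\omega^2-\omega^{-2})-\frac12\log\omega$. This vanishes at $\omega=1$, where the two intervals of the support touch, and it is positive when they are separated.
\end{example}

\section{The Flow of the Partition Function in $N$}\label{section flow}

Fix a Gibbs tuple $x$ with law $\mu$, potential $V$ and cutoff $R$. Fix also $\Lambda'\ge0$, and put
\[ \mathcal V(\nu)=\nu(V)+\Lambda'\|\nu-\mu\|^2,\qquad Z_N=\int_{\|A_i\|\le R}e^{-N^2\mathcal V(\nu_A)}\,dA,\qquad f_N=\log Z_N+\frac n2N^2\log N . \]
Let $\P_N$ be the corresponding probability measure on $(M_N^{sa})^n$. We will estimate
\begin{equation}\label{eq increment}
\frac{f_{N+1}-f_N}N=\frac1N\log\frac{Z_{N+1}}{Z_N}+n\log N+\frac n2+o(1)
\end{equation}
from both sides, and compare it with
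\begin{equation}\label{eq psi}
\psi\equiv2\big(\chid(x)-\mu(V)\big)=n\log(2\pi e)+\frac n2-\Tr_\tau\log K(x)-c_\mu(V)-\mu(V).
\end{equation}

\subsection{Bordered Matrices}

Let $A$ be a tuple of bounded self-adjoint operators on a Hilbert space with a unit vector $e$, decomposed along $\C e\oplus e^\perp$ as in Equation \ref{eq border}. Its {\bf border data} are the numbers $a_i$ and $\eta_{ij}(w)=\langle w(A')v_j,v_i\rangle$. We write $(a^x,\eta^x)$ for the border data of $x$ acting on $L^2(\A)$, with $e=1$.

\begin{lemma}\label{lemma border}
Each border datum is a universal polynomial in finitely many vector moments $\phi(w)=\langle w(A)e,e\rangle$. There is a polynomial $E_V$ in finitely many border data such that $E_V(a^x,\eta^x)=c_\mu(V)$ and, uniformly over matrices of size $N+1$ with $\|A_i\|\le R+1$,
\begin{equation}\label{eq energy}
(N+1)^2\mathcal V(\nu_A)-N^2\mathcal V(\nu_{A'})=N\Big(E_V(a,\eta)+\mu(V)+O\big(\|\nu_{A'}-\mu\|+N^{-1}\big)\Big).
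\end{equation}
\end{lemma}

\begin{proof}
Let $P$ be the projection onto $e$. For $w=t_{i_1}\cdots t_{i_k}$,
\[ \eta_{ij}(w)=\langle A_iP^\perp A_{i_1}P^\perp\cdots A_{i_k}P^\perp A_je,e\rangle . \]
Substituting $P^\perp=1-P$ proves the first claim. Conversely, inserting $1=P+P^\perp$ between the letters of $w$ expresses $\phi(w)$ as a universal polynomial in the border data.

For matrices and $k\ge1$, expand $\Tr w(A')=\Tr\prod_l\big((1-P)A_{i_l}\big)$. The result is $\Tr w(A)-\Tr w(A')=c_\phi(w)$, in the notation of Equation \ref{eq c}; this also holds for $w=1$. Let $E_V$ be $c_\phi(V)$, written in terms of the border data. For $x$ we have $\phi=\mu$, so $E_V(a^x,\eta^x)=c_\mu(V)$. For matrices,
\[ (N+1)\Tr V(A)-N\Tr V(A')=NE_V(a,\eta)+(N+1)\nu_A(V). \]
The matrix $A_i-0\oplus A_i'$ has trace norm at most $4(R+1)$. So $|\Tr w(A)-\Tr w(A')|\le4k(R+1)^k$ for $k\ge1$, and hence $\|\nu_A-\nu_{A'}\|=O(1/N)$. It follows that $\nu_A(V)=\mu(V)+O(\|\nu_{A'}-\mu\|+N^{-1})$, and that
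\[ (N+1)^2\|\nu_A-\mu\|^2-N^2\|\nu_{A'}-\mu\|^2=O\big(N\|\nu_{A'}-\mu\|+1\big). \]
This proves Equation \ref{eq energy}.
\end{proof}

Adding a row may push an eigenvalue slightly past the cutoff. The next lemma shows that this is harmless. Let $Z_N^\delta$ be the integral of $e^{-N^2\mathcal V(\nu_A)}$ over those tuples for which each $A_i$ has norm at most $R+\delta$, and has at most two eigenvalues outside $[-R,R]$.

\begin{lemma}\label{lemma wall}
There is a constant $C$ such that $Z_N^\delta\le N^Ce^{CN\delta^{1/4}}Z_N$ for all $N\ge2$ and $0<\delta\le\min\{1,R^2\}$.
\end{lemma}

\begin{proof}
Apply the Weyl integration formula to each $A_i$, with unordered eigenvalues. There are $N^{O(1)}$ ways to specify which eigenvalues lie in $(R,R+\delta]$ and which lie in $[-R-\delta,-R)$. Each choice gives a product region. Fix all the variables except one exceptional eigenvalue $\lambda$, say $\lambda>R$. As a function of $\lambda\in[-R-1,R+1]$, the integrand is $p(\lambda)e^{-g(\lambda)}$, where $p\ge0$ is a polynomial of degree at most $2N$ and $g$ is $O(N)$-Lipschitz. Let $I=[R-\sqrt\delta,R]$. Chebyshev's bound on the growth of a polynomial outside an interval, and Markov's bound on its derivative, give respectively
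\[ \sup_{[R,R+\delta]}p\le e^{O(N\delta^{1/4})}\sup_Ip,\qquad\quad \sup_Ip\le\frac{O(N^2)}{\sqrt\delta}\int_Ip . \]
Hence $\int_R^{R+\delta}pe^{-g}\le O(N^2)\,e^{O(N\delta^{1/4})}\int_Ipe^{-g}$. We apply this in turn to each of the exceptional eigenvalues, of which there are at most $2n$. The resulting integral is at most $Z_N$.
\end{proof}

\subsection{Removing a Row}

For $\e>0$ and a tuple $A'$ of size $N$, define a positive definite matrix on $\C^{nN}$ by
\[ H=H(A')=|K(A')|+\e . \]
The norm of $K(Y)$ is bounded over all operator tuples with $\|Y_i\|\le R$. So continuous functions of $K(Y)$ are uniform limits of polynomials in $Y$. In particular, if $\|A_i'\|\le R$ and $\nu_{A'}\to\mu$, then
\begin{equation}\label{eq det H}
\frac1N\log\det H\to\Tr_\tau\log(K(x)+\e).
\end{equation}
Let $\gamma_{A'}$ be the Gaussian probability measure on $\C^{nN}$ with density
\begin{equation}\label{eq Gaussian}
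(N/\pi)^{nN}\,\det H\;e^{-N\langle Hv,v\rangle}.
\end{equation}

\begin{proposition}\label{prop upper}
Suppose that $\nu_A\to\mu$ in $\P_{N+1}$-probability along some sequence of integers $N$. Then $\limsup N^{-1}(f_{N+1}-f_N)\le\psi$ along this sequence.
\end{proposition}

\begin{proof}
The measure $\P_{N+1}$ is unitarily invariant. So $\langle w(A)e,e\rangle-\tr w(A)$ has second moment $O(1/N)$, where $e$ is the first basis vector. By Lemma \ref{lemma border}, the border data of $A$ converge in probability to $(a^x,\eta^x)$. Polynomial approximation and Proposition \ref{prop structure}(3) then give
\[ \langle H(A')v,v\rangle\to n+\e\Var(x)\quad\text{in probability}. \]
Hence there are events of probability at least $\frac12$ on which, uniformly,
\[ \|\nu_{A'}-\mu\|=o(1),\qquad E_V(a,\eta)=c_\mu(V)+o(1),\qquad\langle Hv,v\rangle\le n+\e\Var(x)+o(1). \]
Since the density \ref{eq Gaussian} has integral $1$, for fixed $A'$ the last condition confines $v$ to a set of Lebesgue measure at most
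\[ (\pi/N)^{nN}(\det H)^{-1}e^{N(n+\e\Var(x)+o(1))}. \]
Also $a\in[-R,R]^n$ and $\|A_i'\|\le R$. Integrating over these events, and using Equations \ref{eq volume}, \ref{eq energy} and \ref{eq det H}, we obtain
\[ \frac1N\log\frac{Z_{N+1}}{Z_N}\le n\log\frac{2\pi e}N+\e\Var(x)-\Tr_\tau\log(K(x)+\e)-c_\mu(V)-\mu(V)+o(1). \]
Substitute this in Equation \ref{eq increment} and let $\e\downarrow0$.
\end{proof}

\subsection{Adding a Row}

\begin{proposition}\label{prop lower}
Suppose that $\nu_{A'}\to\mu$ in $\P_N$-probability along some sequence of integers $N$. Then $\liminf N^{-1}(f_{N+1}-f_N)\ge\psi-C\,m(x)$ along this sequence, where $C=C(n,V,R)$.
\end{proposition}

\begin{proof}
Choose events $\mathcal G_N$ with $\P_N(\mathcal G_N)\ge\frac12$ on which $\|\nu_{A'}-\mu\|\to0$ uniformly. All the limits below are uniform over $A'\in\mathcal G_N$. Fix $\e>0$, and fix $\delta$ as in Lemma \ref{lemma wall}. We border $A'$ by any $a_i\in[\tau(x_i),\tau(x_i)+1/N]$ and by a column $v$ drawn from $\gamma_{A'}$.

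The covariance of $v$ is $N^{-1}H^{-1}$, and $\|H^{-1}\|\le1/\e$. So a quadratic form in $v$ with bounded matrix has variance $O(1/N)$. The mean of $\eta_{ij}(w)$ is $\tr(w(A')[H^{-1}]_{ji})$. Therefore, in $\gamma_{A'}$-probability,
\begin{equation}\label{eq limits}
\langle Hv,v\rangle\to n,\qquad\eta_{ij}(w)\to\eta^\e_{ij}(w)\equiv\tau\big(w(x)[(K(x)+\e)^{-1}]_{ji}\big).
\end{equation}

We claim that $\|A_i\|\le R+\delta$ with probability tending to $1$. Let $r=R+\delta$. By the Schur complement formula, $A_i<r$ if and only if $\langle(r-A_i')^{-1}v_i,v_i\rangle<r-a_i$. The function $(r-\cdot)^{-1}$ is continuous on $[-R,R]$, so the left side converges to
\[ \tau\big((r-x_i)^{-1}[(K(x)+\e)^{-1}]_{ii}\big)\le\tau\big((r-x_i)^{-1}[K(x)^{-1}]_{ii}\big)=\langle(r-x_i')^{-1}v_i^{\mathrm a},v_i^{\mathrm a}\rangle, \]
by Proposition \ref{prop structure}(1). Since $\mathcal N$ reduces $x_i'$, the last quantity can only increase when $v_i^{\mathrm a}$ is replaced by $v_i^{\mathrm a}+v_i^{\mathrm s}$. It is then still strictly less than $r-\tau(x_i)$, by the Schur complement formula for the positive invertible operator $r-x_i$. The same argument applies to $-A_i$, proving the claim. By interlacing, $A_i$ has at most two eigenvalues outside $[-R,R]$.

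So there is a set of columns, of $\gamma_{A'}$-measure at least $\frac12$, on which $A$ lies in the domain of $Z^\delta_{N+1}$ for all our choices of $a$, and on which
\[ E_V(a,\eta)=E_V(a^x,\eta^\e)+o(1),\qquad\langle Hv,v\rangle\ge n-o(1). \]
By Equation \ref{eq Gaussian}, this set has Lebesgue measure at least $\frac12(\pi/N)^{nN}(\det H)^{-1}e^{N(n-o(1))}$. Integrating over it, over $a$, and over $A'\in\mathcal G_N$, we obtain
\[ \frac1N\log\frac{Z^\delta_{N+1}}{Z_N}\ge n\log\frac{2\pi e}N-\Tr_\tau\log(K(x)+\e)-E_V(a^x,\eta^\e)-\mu(V)-o(1). \]
Now apply Lemma \ref{lemma wall} and Equation \ref{eq increment}, and let $N\to\infty$, $\delta\downarrow0$ and $\e\downarrow0$, in this order. Since $K(x)^{-1}$ is integrable, $\eta^\e_{ij}(w)$ converges to $\eta^0_{ij}(w)\equiv\langle w(x')v_j^{\mathrm a},v_i^{\mathrm a}\rangle$. Thus
\[ \liminf\frac{f_{N+1}-f_N}N\ge\psi+E_V(a^x,\eta^x)-E_V(a^x,\eta^0). \]
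Finally, $|\eta^x_{ij}(w)-\eta^0_{ij}(w)|=|\langle w(x')v_j^{\mathrm s},v_i^{\mathrm s}\rangle|\le R^{|w|}m(x)$. The arguments of the polynomial $E_V$ are bounded in terms of $R$, so its two values differ by at most $C\,m(x)$.
\end{proof}

\subsection{The Proof of Theorem \ref{thm main}}

Let $F_N=f_N/N^2$ and $F=\limsup_NF_N$. We do not know that $F_N$ converges, so Propositions \ref{prop upper} and \ref{prop lower} cannot simply be summed over $N$. Instead we use them at well-chosen dimensions.

\begin{lemma}\label{lemma sequences}
Suppose that $F$ is finite. There is a sequence of integers $N\to\infty$ along which $F_{N+1}\to F$ and $\liminf N^{-1}(f_{N+1}-f_N)\ge2F$. There is another along which $F_N\to F$ and $\limsup N^{-1}(f_{N+1}-f_N)\le2F$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. We claim that infinitely many $N$ satisfy both $F_{N+1}\ge F-\delta$ and $F_{N+1}-F_N\ge-\delta/N$. If not, then for all $N\ge N_0$ the inequality $F_{N+1}\ge F-\delta$ implies $F_N>F_{N+1}+\delta/N$. There are arbitrarily large $M$ with $F_M\ge F-\delta$, and descending from $M$ gives $F_{N_0}\ge F-\delta+\delta\sum_{N_0\le N<M}1/N$. This is impossible, as the sum diverges.

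Similarly, infinitely many $N$ satisfy both $F_N\ge F-\delta$ and $F_{N+1}-F_N\le\delta/N$, for otherwise $F_N\to\infty$. Now let $\delta\downarrow0$, and use
\[ f_{N+1}-f_N=N^2(F_{N+1}-F_N)+(2N+1)F_{N+1}=(N+1)^2(F_{N+1}-F_N)+(2N+1)F_N .\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $\mathcal C\subseteq\Sigma_R$ be closed. Covering it by finitely many small neighborhoods, the definition of $\chi_R$ gives
\begin{equation}\label{eq Laplace}
\limsup_{N\to\infty}\Big(F_N+\frac1{N^2}\log\P_N(\nu_A\in\mathcal C)\Big)\le\max_{\mathcal C}(\chi_R-\mathcal V).
\end{equation}
Restricting the integral to a neighborhood of one law $\nu$ gives $F\ge\chi_R(\nu)-\mathcal V(\nu)$. Hence $F=\max_{\Sigma_R}(\chi_R-\mathcal V)$.

Take $\Lambda'=\Lambda+1$. By Inequality \ref{eq Gibbs}, $\mu$ is then the unique maximizer, and $F=\chi(x)-\mu(V)$. By Inequality \ref{eq Laplace}, $\nu_A\to\mu$ in $\P_N$-probability along every sequence on which $F_N\to F$. So Proposition \ref{prop upper} applies to the first sequence of Lemma \ref{lemma sequences}, and Proposition \ref{prop lower} applies to the second. They give $\psi-C\,m(x)\le2F\le\psi$. By Equation \ref{eq psi}, this is the theorem.
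\end{proof}

\begin{proof}[Proof of Corollary \ref{cor free energy}]
Take $\Lambda'=0$. Every neighborhood of $\mu$ has $\P_N$-probability tending to $1$, and $\nu(V)$ is nearly constant on small neighborhoods. Hence $\chi(x)-\mu(V)=\limsup F_N$, and likewise with $\liminf$ on both sides. We saw above that $\limsup F_N$ is the maximum of $\chi_R(\nu)-\nu(V)$, and this did not use the Gibbs property. The maximum is finite, so $x$ is a Gibbs tuple. If $m(x)=0$, then Propositions \ref{prop upper} and \ref{prop lower} give $f_{N+1}-f_N=N\psi+o(N)$ along the full sequence. Summing, $F_N\to\psi/2$.
\end{proof}

\section{Beyond the Unification Conjecture}\label{section unification}

This section proves Theorem \ref{thm gap}. The example consists of one small variable, together with many weak cubic measurements of it. The measurements are spread so thinly that they create no condensate. We show that, once noise has obscured the small variable, non-commutative polynomials in the measurements cannot recover it. The integral defining $\chi^\ast$ therefore counts the measurements as if they were pure noise.

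\subsection{The Example}

Fix $\beta\ge1$, an integer $d$, and $\delta>0$. Put
\[ \e=\sqrt{\beta/d},\qquad\theta=\frac1{48\sqrt\beta},\qquad\bar\theta=\sqrt{1-\theta^2}. \]
We take $d$ so large that
\begin{equation}\label{eq d large}
50\,\e^2\sqrt d<1\qquad\text{and}\qquad64\,\e\,\theta^{-3}\le\tfrac14 .
\end{equation}
Let $y,b_1,\ldots,b_d,s_1,\ldots,s_d$ be free standard semicircular variables. Set $n=2d+1$ and
\begin{equation}\label{eq example}
p_k=yb_kyb_ky,\qquad g_k=s_k+\e p_k,\qquad x=(\delta y,\,b_1,\ldots,b_d,\,g_1,\ldots,g_d).
\end{equation}
The map $G\colon x\mapsto(y,b,s)$ is a triangular polynomial map with a polynomial inverse. On $N\times N$ matrices it multiplies volume by $\delta^{-N^2}$. So $\chi(\tilde x)=\chi(G(\tilde x))+\log\delta$ for every tuple $\tilde x$. A standard semicircular family maximizes $\chi(\nu)-\frac12\sum_i\nu(t_i^2)$, cf.\ \cite{V2}. Hence $x$ is a Gibbs tuple with potential $V=\frac12\sum_iG_i^2$ and $\Lambda=0$, and
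\begin{equation}\label{eq chi example}
\chi(x)=\frac n2\log(2\pi e)+\log\delta .
\end{equation}

We identify the $L^2$ space of a free semicircular family with the full Fock space, whose orthonormal basis consists of the strings of generators (letters). Polynomials correspond to finite combinations of strings. We write $\odot$ for concatenation, and juxtaposition for the operator product. Multiplication by a letter, on either side, is the sum of the operators that create and annihilate that letter on that side. In particular, a product of letters in which neighbors are distinct equals their concatenation. The difference quotient with respect to a letter $l$ has adjoint $\alpha\tensor\gamma\mapsto\alpha\odot l\odot\gamma$. More generally, if $D$ is the derivation with values $Dl=\sum u\tensor w$ on the letters, then the chain rule gives
\begin{equation}\label{eq D adjoint}
D^\ast(\alpha\tensor\gamma)=\sum_l\sum(\alpha u^\ast)\odot l\odot(w^\ast\gamma).
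\end{equation}
We will apply this with
\[ \del_yp_k=1\tensor b_kyb_ky+yb_k\tensor b_ky+yb_kyb_k\tensor1,\qquad\del_{b_k}p_k=y\tensor yb_ky+yb_ky\tensor y . \]

\subsection{Absence of Condensation}

\begin{lemma}\label{lemma uncondensed}
The tuple $x$ is uncondensed.
\end{lemma}

\begin{proof}
Let $D_y,D_{b_k},D_{g_k}$ be the difference quotients with respect to the generators $(y,b,g)$. Thus $D_ys_k=-\e\,\del_yp_k$ and $D_{b_k}s_k=-\e\,\del_{b_k}p_k$. By Equation \ref{eq adjoint}, $\mathcal N$ is the closed span of the vectors $D^\ast(\alpha\tensor1)$, where $D$ is one of these derivations and $\alpha$ is a polynomial. Equation \ref{eq D adjoint} gives
\begin{align}
D_{g_k}^\ast(\alpha\tensor1)&=\alpha\odot s_k,\label{eq Tg}\\
D_{b_k}^\ast(\alpha\tensor1)&=\alpha\odot b_k-\e\,(B_k\alpha)\odot y,\label{eq Tb}\\
D_y^\ast(\alpha\tensor1)&=\alpha\odot y-\e\sum_k\Big((C_k\alpha)\odot b_k+(\alpha b_kyb_ky)\odot s_k\Big),\label{eq Ty}
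\end{align}
where
\[ B_k\alpha=(\alpha y)\odot s_k\odot(yb_k)+(\alpha yb_ky)\odot s_k,\qquad C_k\alpha=\alpha\odot s_k\odot(yb_ky)+(\alpha b_ky)\odot s_k\odot y . \]
Each letter has operator norm $2$, so $\|B_k\|\le10$ and $\|C_k\|\le5$. By continuity, the right sides of Equations \ref{eq Tg}--\ref{eq Ty} lie in $\mathcal N$ for every $\alpha\in L^2(\A)$. Combining them,
\[ \Big(\alpha-\e^2\sum_kB_kC_k\alpha\Big)\odot y\in\mathcal N . \]
In every string occurring in $B_k\alpha$, the last letter of type $s$ is $s_k$. So the $B_k$ have orthogonal ranges, and $\|\e^2\sum_kB_kC_k\|\le50\,\e^2\sqrt d<1$. Hence $\mathcal N$ contains every vector $\alpha\odot y$. By Equations \ref{eq Tg} and \ref{eq Tb}, it also contains every $\alpha\odot s_k$ and every $\alpha\odot b_k$. Thus $\mathcal N=L^2_0$, and $m(x)=0$ by Proposition \ref{prop structure}(1).
\end{proof}

Setting $\alpha=1$ above gives the conjugate variables of $x$. The conjugate variable of $g_k$ is $s_k$. That of $b_k$ is
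\begin{equation}\label{eq h}
b_k-\e h_k,\qquad\text{where}\quad h_k=ys_kyb_ky+yb_kys_ky .
\end{equation}
That of $\delta y$ has squared norm $(1+3\beta)/\delta^2$.

\subsection{The Effect of Noise}

Let $z$ be a further free standard semicircular variable, and put $y_1=\theta y+\bar\theta z$ and $y_2=\bar\theta y-\theta z$. Then $y_1,y_2,b,s$ are free standard semicircular variables, and
\[ y=\theta y_1+\bar\theta y_2 . \]
Let $\mathbb E$ be the conditional expectation onto $W^\ast(y_1,b,g)$.

\begin{lemma}\label{lemma hidden}
For each $k$, $\|\mathbb Ep_k\|_2\le\frac12$ and $\|\mathbb Eh_k\|_2\le\frac12$.
\end{lemma}

\begin{proof}
We work in the Fock space on the letters $y_1,y_2,b_k,s_k$. Let $D$ be the derivation with $Dy_2=1\tensor1$, $Ds_k=-\e\bar\theta\,\del_yp_k$, and $Dy_1=Db_k=0$. Then $Dg_k=0$. So $D^\ast(\alpha\tensor\gamma)$ is orthogonal to every polynomial in $(y_1,b,g)$. By Equation \ref{eq D adjoint}, the vector $\alpha\odot y_2\odot\gamma$ therefore has the same conditional expectation as
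\begin{equation}\label{eq replace}
\e\bar\theta\sum_k\Big[\alpha\odot s_k\odot(yb_kyb_k\gamma)+(\alpha b_ky)\odot s_k\odot(yb_k\gamma)+(\alpha b_kyb_ky)\odot s_k\odot\gamma\Big].
\end{equation}
Define a linear map $\mathcal R$ on polynomials as follows. A string containing $y_2$ is split at its first $y_2$, and is sent to the vector \ref{eq replace}. All other strings are sent to $0$. If $\Pi$ is the projection onto the strings without $y_2$, then
\begin{equation}\label{eq recursion}
\mathbb E\zeta=\mathbb E\Pi\zeta+\mathbb E\mathcal R\zeta
\end{equation}
for every polynomial $\zeta$.

The {\em pattern} of a string is the sequence of symbols $y_1,y_2,b,s$ obtained by erasing the indices $k$. Let $\zeta_\pi$ be the component of $\zeta$ with pattern $\pi$, let $\#\pi$ be the number of symbols $y_2$ in $\pi$, and set
\[ \|\zeta\|_\theta=\sum_\pi\theta^{\#\pi}\|\zeta_\pi\|_2 . \]
We claim that $\|\mathcal R\zeta\|_\theta\le\frac12\|\zeta\|_\theta$. It suffices to treat a vector $\zeta$ with a single pattern, so that the splitting takes place at a fixed position. Expand the products in \ref{eq replace} into creations and annihilations. Since $y\perp b_k$, an annihilation applied directly after a creation gives $0$. So there are $5+9+5=19$ terms, each of which is summed over $k$. Within one term, different values of $k$ give orthogonal vectors, because $s_k$ occupies a fixed position.

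Three of the terms have no annihilation. Each removes one $y_2$, which multiplies the weight by $\theta^{-1}$. Each creates two letters $y=\theta y_1+\bar\theta y_2$, and each of these multiplies the weighted norm by $\theta+\bar\theta\theta\le2\theta$. The sum over $k$ contributes a factor $\sqrt d$. Together, these terms have weighted norm at most $12\,\theta\e\sqrt d\,\|\zeta\|_\theta=\frac14\|\zeta\|_\theta$.

Each of the other $16$ terms annihilates a letter $b_k$ next to the splitting position. Its $k$th summand is therefore a contraction applied to the component of $\zeta$ that has $b_k$ in that place. These components are orthogonal, so the sum over $k$ has $L^2$-norm at most $\|\zeta\|_2$. The sum involves at most four patterns, and $\#\pi$ drops by at most $3$. Together, these terms have weighted norm at most $64\,\e\theta^{-3}\|\zeta\|_\theta\le\frac14\|\zeta\|_\theta$. This proves the claim.

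Now let $q$ be a polynomial in $(y_1,b,g)$. Iterating Equation \ref{eq recursion},
\[ \langle\zeta,q\rangle=\sum_{j<r}\langle\Pi\mathcal R^j\zeta,q\rangle+\langle\mathcal R^r\zeta,q\rangle . \]
The map $\mathcal R$ creates a letter of type $s$ and never annihilates one. So every string in $\mathcal R^r\zeta$ has length at least $r$, and the last term vanishes for large $r$. Since $\|\Pi\,\cdot\,\|_2\le\|\cdot\|_\theta$, we conclude that $\|\mathbb E\zeta\|_2\le2\|\zeta\|_\theta$. Finally, $\|p_k\|_\theta\le8\theta^3$ and $\|h_k\|_\theta\le16\theta^3$, while $\theta\le\frac1{48}$.
\end{proof}

\subsection{The Proof of Theorem \ref{thm gap}}

Let $t_0=\delta^2\bar\theta^2/\theta^2$, and consider the tuple
\[ \tilde x=(\delta y+\sqrt{t_0}\,z,\ b,\ g)=(\delta\theta^{-1}y_1,\ b,\ g). \]
By Section \ref{sect Fisher}, the conjugate variables of $g_k$ and $b_k$ in $\tilde x$ are $\mathbb Es_k=g_k-\e\mathbb Ep_k$ and $b_k-\e\mathbb Eh_k$. We have $\|g_k\|_2^2=1+\e^2$, $\langle g_k,p_k\rangle=\e$ and $\langle b_k,h_k\rangle=0$. Therefore
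\[ \Phi_{g_k}(\tilde x)=1-\e^2+\e^2\|\mathbb Ep_k\|_2^2,\qquad\Phi_{b_k}(\tilde x)=1+\e^2\|\mathbb Eh_k\|_2^2 . \]
By Lemma \ref{lemma hidden} and the inequality $\log(1+u)\le u$,
\begin{equation}\label{eq log sum}
\sum_{i=2}^n\log\Phi_i(\tilde x)\le-\frac{d\e^2}2=-\frac\beta2 .
\end{equation}

Let $x(t)$ denote the semicircular perturbation of $x$ in Equation \ref{eq chistar}. For $t\ge t_0$, it has the law of $\tilde x$ perturbed by free semicircular variables of variances $(t-t_0,t,\ldots,t)$. For $t<t_0$ and $i\ge2$, we have $\Phi_i(x(t))\le\Phi_i(x)\le1+2\e^2\le3$. So Inequality \ref{eq Stam} gives, for all $t>0$,
\[ \Phi_1(x(t))\le\Big(\frac{\delta^2}{1+3\beta}+t\Big)^{-1},\qquad\Phi_i(x(t))\le\big(\Phi_i(\tilde x)^{-1}+t\big)^{-1}+3\cdot\mathbf 1_{t<t_0}\quad(i\ge2). \]
Note that $\int_0^\infty\big(\frac1{1+t}-\frac1{u+t}\big)\,dt=\log u$. Substituting these bounds in Equation \ref{eq chistar}, and using Equation \ref{eq chi example} and Inequality \ref{eq log sum}, we find
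\[ \chi^\ast(x)-\chi(x)\ge\frac\beta4-\frac12\log(1+3\beta)-\frac{3d\delta^2}{\theta^2}. \]
Choose $\beta$ so that the first two terms add up to at least $L+1$. Then choose $d$ to satisfy the inequalities \ref{eq d large}, and finally choose $\delta$ so that $3d\delta^2\le\theta^2$. This gives $\chi(x)\le\chi^\ast(x)-L$. By Lemma \ref{lemma uncondensed} and Theorem \ref{thm main}, $\chi(x)=\chid(x)$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{ASS} M.~Aizenman, R.~Sims and S.~Starr, \emph{Extended variational principle for the Sherrington--Kirkpatrick spin-glass model}. Phys. Rev. B 68 (2003), 214403.

\bibitem{Austin} T.~Austin, \emph{Entropy and determinants for unitary representations}. Preprint, 2024.

\bibitem{BCG} P.~Biane, M.~Capitaine and A.~Guionnet, \emph{Large deviation bounds for matrix Brownian motion}. Invent. Math. 152 (2003), 433--459.

\bibitem{BZJ} E.~Br\'ezin and J.~Zinn-Justin, \emph{Renormalization group approach to matrix models}. Phys. Lett. B 288 (1992), 54--58.

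\bibitem{CK} B.~Collins and T.~Kemp, \emph{Liberation of projections}. J. Funct. Anal. 266 (2014); arXiv:1211.6037.

\bibitem{Dab10} Y.~Dabrowski, \emph{A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption}. J. Funct. Anal. 258 (2010), 3662--3674.

\bibitem{Dab16} Y.~Dabrowski, \emph{A Laplace principle for Hermitian Brownian motion and free entropy}. Preprint, 2016.

\bibitem{Ferrari} F.~Ferrari, \emph{D-brane probes in the matrix model}. Nuclear Phys. B 880 (2014).

\bibitem{Guionnet} A.~Guionnet, \emph{First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models}. Comm. Math. Phys. 244 (2004), 527--569.

\bibitem{GMS} A.~Guionnet and E.~Maurel-Segala, \emph{Combinatorial aspects of matrix models}. ALEA 1 (2006), 241--279.

\bibitem{HS} M.~B.~Halpern and C.~Schwartz, \emph{The algebras of large $N$ matrix mechanics}. Internat. J. Modern Phys. A 14 (1999).

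\bibitem{Hamdi} T.~Hamdi, \emph{Free mutual information for two projections}. arXiv:1710.05986.

\bibitem{HMU} F.~Hiai, T.~Miyamoto and Y.~Ueda, \emph{Orbital approach to microstate free entropy}. Internat. J. Math. 20 (2009); arXiv:math/0702745.

\bibitem{IU} M.~Izumi and Y.~Ueda, \emph{Remarks on free mutual information and orbital free entropy}. Nagoya Math. J. 220 (2015); arXiv:1306.5372.

\bibitem{Jekel20} D.~Jekel, \emph{An elementary approach to free entropy theory for convex potentials}. Anal. PDE 13 (2020), 2289--2374.

\bibitem{Jekel26} D.~Jekel, \emph{On counterexamples to the unification of free entropy}. arXiv:2610.27243.

\bibitem{OpenAI} OpenAI, \emph{A finite-entropy separation of microstates and nonmicrostates free entropy}. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{V2} D.~Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, II}. Invent. Math. 118 (1994), 411--440.

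\bibitem{V5} D.~Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, V}. Invent. Math. 132 (1998), 189--227.

\bibitem{V6} D.~Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, VI}. Adv. Math. 146 (1999), 101--166.

\bibitem{Vsurvey} D.~Voiculescu, \emph{Free entropy}. Bull. London Math. Soc. 34 (2002), 257--278.

\end{thebibliography}

\end{document}
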